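\documentclass[12pt,reqno]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}
\title[Compactness and collapsing]{Compactness and collapsing for \\ ALE scalar-flat K\"ahler surfaces}
\author{Claude}
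\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a compactness theorem for ALE scalar-flat K\"ahler surfaces which needs no non-collapsing hypothesis, and which allows the complex structure and the K\"ahler class to vary freely. If the group $\Gamma$ at infinity is fixed and $b_2$ is bounded, then any sequence subconverges after scaling, smoothly away from finitely many points, to a nontrivial metric on a deformation of $\CC^2/\Gamma$. We then decide exactly when collapsing occurs: the ALE scalar-flat K\"ahler metrics on $X$ are uniformly non-collapsed if and only if $c_1^2(X)+4/|\Gamma|>0$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\begin{definition}
Let $\Gamma\subset \mathrm U(2)$ be a finite group acting freely on $S^3$. A complete K\"ahler surface $(X,g,J)$ is \emph{ALE with group $\Gamma$} if the complement of a bounded open set has a chart onto $\{|x|\ge R\}/\Gamma$ in which, for some $\mu>1$ and all $k\geq 0$,
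\[
|\partial^k(g-g_0)|+|\partial^k(J-J_0)|\le C_k|x|^{-\mu-k}.
\]
Here $(g_0,J_0)$ is the flat structure of $\CC^2$. We abbreviate ``scalar-flat K\"ahler'' to SFK. We call $X$ \emph{minimal} if it contains no $(-1)$-curve.
\end{definition}

\begin{definition}
The \emph{non-collapsing constant} of $g$ is the scale-invariant number
\[
\V(g)=\inf_{x\in X}\ \inf_{r>0}\ r^{-4}\Vol(B_r(x)).
\]
\end{definition}

Kronheimer \cite{Kr} described the moduli spaces of hyperk\"ahler ALE metrics, together with all of their degenerations. For ALE SFK metrics there is no Ricci bound, and the known compactness theorems assume that the volume does not collapse. This is so for the orbifold theorem of Tian--Viaclovsky \cite{TV2,TV3}. The theorem of Han--Viaclovsky \cite{HV2}, which excludes orbifold points, assumes in addition that the surface is minimal, that its complex structure is fixed, and that the K\"ahler classes stay in a compact subset of the K\"ahler cone.

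Our first theorem makes none of these four assumptions. It describes the degenerations of the whole moduli space.

\begin{theorem}\label{compactness}
Let $(X_i,g_i,J_i)$ be non-flat ALE SFK surfaces with the same group $\Gamma$ and with $\sup_i b_2(X_i)<\infty$. After rescaling the metrics and passing to a subsequence, there exist
\begin{itemize}
\item a normal affine surface $Y\subset\CC^N$ which is a deformation of $\CC^2/\Gamma$,
\item a finite set $\Sigma\subset Y$ containing $\Sing Y$,
\item an SFK metric $g_\infty$ on $Y\setminus\Sigma$ which is ALE at infinity,
\item Remmert reductions $w_i:X_i\to Y_i\subset \CC^N$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item Let $U$ be a union of small balls centered at the points of $\Sigma$. For large $i$ there are embeddings $\psi_i:Y\setminus U\to X_i$ such that
\[
\psi_i^*g_i\to g_\infty,\qquad \psi_i^*J_i\to J_Y\qquad\text{in } C^k_{-3/2}\text{ for every }k,
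\]
and $w_i\circ\psi_i$ converges smoothly to the inclusion on compact sets. For large $i$, $w_i$ maps the rest of $X_i$ into any given neighborhood of $\overline U$.
\item Let $\omega_E$ be the Euclidean form of $\CC^N$. There are constants $C,m$ such that, near $\Sigma$,
\[
C^{-1}\omega_E^2\le\omega_\infty^2\le C\operatorname{dist}_{\CC^N}(\cdot,\Sigma)^{-m}\,\omega_E^2 .
\]
\item The limit is not the flat cone with $\Sigma$ contained in a vertex. If the $X_i$ are minimal, then $\Sigma=\Sing Y$ and $g_\infty$ is not flat.
\end{enumerate}
\end{theorem}

Thus bubbling and collapsing are both confined to finitely many points of an affine surface. For minimal surfaces the bound on $b_2$ is automatic \cite{HRS}.

We outline the proof. We scale so that the end is uniformly close to the flat cone, and then propagate convergence from the end into the interior. On an SFK surface the norms of holomorphic sections of $K_X$ and of $-K_X$ obey the maximum principle, which controls the volume form. In Section~\ref{schwarzsec} we prove a Schwarz lemma which bounds the gradients of holomorphic functions by their boundary values. In Section~\ref{convsec} these two bounds give convergence wherever the limiting sections do not all vanish.

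\subsection{Collapsing results}
We next ask when the non-collapsing hypothesis holds automatically. Since $H^2(X,\RR)\cong H^2_c(X,\RR)$, the number $c_1^2(X)$ is defined. Put
\[
\C(X)=c_1^2(X)+\frac4{|\Gamma|}.
\]
For an SFK metric, $\C(X)>0$ says that $\int_X|Ric|^2<32\pi^2/|\Gamma|$. Han and Viaclovsky showed that this condition implies non-collapsing, and it is the source of their global existence theorems. We show that it is also necessary, for every group and every topological type.

\begin{theorem}\label{dichotomy}
Let $(X,g,J)$ be an ALE SFK surface with group $\Gamma$.
\begin{enumerate}
\item[(a)] \textup{(\cite[\S2.4]{HV2})} If $\C(X)>0$, then all ALE SFK metrics on $X$ with group $\Gamma$ satisfy a uniform Sobolev inequality and a uniform positive lower bound for $\V$.
\item[(b)] If $\C(X)\le0$, then there are arbitrarily small deformations $J'$ of $J$ such that the fixed complex surface $(X,J')$ carries ALE SFK metrics $g_i$ with group $\Gamma$ and $\V(g_i)\to0$.
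\end{enumerate}
\end{theorem}

So when $\C(X)\le 0$, orbifold compactness fails for the moduli space. The obstruction is algebraic. Let $\hat X=X\cup D$ be the orbifold compactification and let $L=-(K_{\hat X}+D)$. We will see that $L^2=\C(X)$.

\begin{theorem}\label{ray}
Let $X$ be an ALE K\"ahler surface all of whose irreducible compact curves are $(-1)$-curves, and suppose that $L$ is not big. Let $\omega_i$ be SFK forms on $X$ with $\omega_i-\omega_0=O(r^{-3/2})$ in the fixed chart $z$ of \S\ref{facts}. If
\[
[\omega_i]=2\pi\lambda_i\,c_1(X),\qquad\lambda_i\to\infty,
\]
then $\V(\omega_i)\to0$.
\end{theorem}

In Section~\ref{gensec} we show that if $\C(X)\le0$, then a very general deformation satisfies the hypotheses on $X$. Theorems~\ref{ray} and~\ref{dichotomy} are proved in Section~\ref{raysec}. The K\"ahler classes in Theorem~\ref{ray} are unbounded, so there is no conflict with the existence conjecture of \cite{HV2}, which we do not address.

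\begin{corollary}\label{minres}
The ALE SFK metrics on the smooth manifold underlying the minimal resolution of $\CC^2/\Gamma$ are uniformly non-collapsed if and only if $\Gamma\subset\mathrm{SU}(2)$ or $\Gamma$ is conjugate to $\frac13(1,1)$, $\frac15(1,2)$ or $\frac17(1,3)$.
\end{corollary}

These are precisely the Artin components treated globally in \cite{Kr} and \cite{HV2}.

\begin{corollary}\label{yamabe}
The Yamabe constants of the self-dual conformal classes of positive type on $\#_k\CC\PP^2$ have infimum zero if and only if $k\ge4$.
\end{corollary}

For $k\ge5$ this follows from LeBrun--Maskit \cite{LM}, by a different method. Our contribution is the borderline case $k=4$.

\subsection{Earlier work}
Bounding the Sobolev constant by the Gauss--Bonnet and signature formulas is the method of \cite{CLW,HV2}. Recently Zhang--Zhou \cite{ZZ} studied limits of polarized constant scalar curvature surfaces, again in the non-collapsed case, and Yao \cite{Ya} treated uniqueness of ALE SFK metrics.

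Our Schwarz lemma combines the Chern--Lu inequality with a weighted integration by parts modeled on that of Chen--Cheng \cite{CC1}. We also use their regularity theorems. Following holomorphic functions of polynomial growth along the sequence is an idea from \cite{HV2}, and it rests on \cite{HRS}. Wahl singularities of unbounded index arise in a fixed smoothing through antiflips \cite{HTU,EU}. This suggested that collapsing should occur, but our proof does not use it.

\section{Preliminaries}

\subsection{Notation}
We write $dd^c=\sqrt{-1}\partial\bar\partial$ and $\Delta f=\tr_\omega dd^cf$. The flat form and Laplacian are $\omega_0=\frac12dd^c|z|^2$ and $\Delta_0$, and $r$ is the radius in a chart. The notation $f=O(r^\delta)$ includes the bounds $|\partial^kf|\le C_kr^{\delta-k}$. The corresponding weighted norms are denoted $C^k_\delta$.

We use the following standard facts on exterior regions \cite{Ba}. Let $\delta<\delta'$ be non-integers, let $m\in\{1,2\}$, and suppose that $f=O(r^{\delta'})$ and $\Delta_0^mf=O(r^{\delta-2m})$.
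\begin{enumerate}
\item[(E1)] If no integer lies between $\delta$ and $\delta'$, then $f=O(r^\delta)$. If $m=1$ and $\delta>-1$, then in any case $f$ is a harmonic polynomial plus $O(r^\delta)$. All bounds depend only on the assumed ones.
\item[(E2)] For an ALE metric, the $C^k_\delta$ norm of a harmonic function which is $O(r^\delta)$ is controlled by its supremum on a fixed compact annulus. The annulus and the constant depend only on $k$, $\delta$ and the decay bounds of the metric.
\end{enumerate}

\subsection{Facts about ALE K\"ahler surfaces}\label{facts}
Let $X$ be an ALE K\"ahler surface.

\smallskip\noindent\textbf{(F1)} (\cite[\S4]{HL}, \cite[\S2]{HRS}, \cite[\S3]{HV1}.) There is a projective rational orbifold $\hat X=X\cup D$. A neighborhood of $D$ is $\mathcal U/\Gamma$, where $\mathcal U$ is a smooth surface and the preimage of $D$ is a curve $\Lambda\cong\PP^1$ with normal bundle $\oo(1)$. We regard $D$ and $K_{\hat X}$ as orbifold divisors, so $D^2=1/|\Gamma|$. There is an orthogonal splitting $H^2(\hat X,\RR)=H^2(X,\RR)\oplus\RR D$, and all classes have type $(1,1)$. By adjunction, $K_{\hat X}=K_c-3D$ with $K_c\cdot D=0$. Hence
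\begin{equation}\label{L}
L=2D-K_c,\qquad L^2=\C(X).
\end{equation}

There is a preferred chart $z$, obtained as follows. Let $\zeta_0$ be the defining section of $\Lambda$. Since $H^1(\PP^1,\oo(-1))=H^1(\PP^1,\oo)=0$, a basis of $H^0(\Lambda,\oo(1))$ extends equivariantly to smooth sections $\zeta_1,\zeta_2$ of $\oo(\Lambda)$ which are holomorphic modulo $\zeta_0^3$. For a suitable basis, $z=(\zeta_1/\zeta_0,\zeta_2/\zeta_0)$ is an ALE chart with $J-J_0=O(r^{-3})$. It identifies a neighborhood of $\Lambda$ smoothly with a neighborhood of the line at infinity in $\PP^2$. Smooth $2$-forms on $\hat X$ are $O(r^{-2})$. If the metric is SFK, then $g-g_0=O(r^{-3/2})$ in this chart (see \cite[\S2.2]{HV2}).

\smallskip\noindent\textbf{(F2)} (\cite{HRS}.) Let $\A_k(X)=H^0(\hat X,\oo(kD))$ be the space of holomorphic functions of growth $O(r^k)$. Taking leading terms gives exact sequences
\[
0\to\A_{k-1}(X)\to\A_k(X)\to\CC[z]^\Gamma_k\to0 .
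\]
The map $X\to\operatorname{Spec}\bigcup_k\A_k(X)$ is the Remmert reduction. Its target is a deformation of $\CC^2/\Gamma$, so it has only quotient singularities \cite{EV1}. The surface $X$ is obtained from the minimal resolution of this target by at most $b_2(X)$ blow-ups.

We fix homogeneous generators $p_1,\dots,p_N$ of $\CC[z]^\Gamma$, of degrees $k_1,\dots,k_N$.

\smallskip\noindent\textbf{(F3)} (\cite[\S8]{HV1}.) An exact real $(1,1)$-form which is $O(r^{-3/2})$ equals $dd^c\phi$ with $\phi=O(r^{1/2})$. At an ALE SFK metric, the linearized scalar curvature operator on potentials is a surjective Fredholm map $C^{k+4,\alpha}_{1/2}\to C^{k,\alpha}_{-7/2}$. So, by the implicit function theorem, SFK metrics persist under small perturbations of the ALE K\"ahler structure.

\subsection{Estimates of Chen--Cheng}
We use two results.

\smallskip\noindent\textbf{(C1)} (\cite[Propositions 6.1 and 1.1]{CC1}, arXiv numbering.) Let $\omega$ be SFK on the unit ball of $\CC^2$. Suppose that $\tr_{\omega_0}\omega$ and $\tr_\omega\omega_0$ are bounded in $L^p$ for some $p>6$. Then on the ball of radius $1/2$ we have $C^{-1}\omega_0\le\omega\le C\omega_0$, and all derivatives of $\omega$ are bounded.

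\smallskip\noindent\textbf{(C2)} (\cite{CC1,CC2}.) On a compact K\"ahler manifold $(M,\beta)$, the metrics $\omega\in[\beta]$ with bounded scalar curvature and bounded entropy $\int\log(\omega^n/\beta^n)\,\omega^n$ are uniformly equivalent to $\beta$.

\subsection{Volume non-collapsing}
The invariant called $\C(X)$ in \cite[\S2.4]{HV2} is the integral $\frac1{4\pi^2}\int(\frac1{24}R^2-\frac12|\mathring{Ric}|^2)$ over the conformal compactification of $X$. The same integral over $(X,g)$ equals $c_1^2(X)$. By conformal invariance the two differ by a boundary term depending only on $\Gamma$, and the flat cone shows that this term is $4/|\Gamma|$. So the two definitions of $\C(X)$ agree.

The energy $\int|Rm|^2$ of an ALE SFK surface is determined by its topology and by $\Gamma$. By \cite{TV2,TV3}, a pointed sequence of such surfaces with bounded energy and $\V\ge v>0$ subconverges to a complete connected orbifold, smoothly away from finitely many points (see \cite[\S2.5]{HV2}). We need only the following consequence.

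\begin{lemma}\label{torsion}
Given $v,e>0$ there is a constant $\Theta$ with the following property. Let $(X,g)$ be ALE SFK with $\V(g)\ge v$ and $\int|Rm|^2\le e$. If $\Omega\subset B_\rho(x)$ is open, $f$ is continuous on $\overline\Omega$, and $\Delta f\ge-1$ on $\Omega$, then
\[
\sup_\Omega f\le\sup_{\partial\Omega}f+\Theta\rho^2 .
\]
\end{lemma}

\begin{proof}
For a single ALE metric the best constant is finite, by the Sobolev inequality and Euclidean volume growth. Suppose that the best constants $\Theta_i$ of a sequence tend to infinity. After scaling there are $\Omega_i\subset B_1(x_i)$ and functions $f_i$ with $\Delta f_i\ge-1$, $\sup_{\partial\Omega_i}f_i=0$ and $\sup f_i\ge\Theta_i/2$.

Extend $h_i=\max(f_i,0)/\Theta_i$ by zero. Then $0\le h_i\le1$ and $\Delta h_i\ge-1/\Theta_i$ weakly. Pass to an orbifold limit $Z$, with smooth convergence off a finite set $P$. The $h_i$ subconverge in $L^2_{loc}(Z\setminus P)$ to a bounded subharmonic function with bounded support. Points are removable and $Z$ is connected and noncompact, so this function is zero.

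By the local maximum principle, $h_i\to0$ uniformly outside the balls of radius $\delta$ which approximate $P$. The definition of $\Theta_i$, applied in the concentric balls of radius $2\delta$, now gives $\sup h_i\le o(1)+4\delta^2$. For small $\delta$ this contradicts $\sup h_i\ge1/2$.
\end{proof}

\section{Compactness I. A Schwarz lemma}\label{schwarzsec}

In this section $(M,\omega)$ is a compact connected SFK manifold of any dimension $n$, with nonempty boundary. If $s\not\equiv0$ is a holomorphic section of $\pm K_M$, then $dd^c\log|s|^2=\pm Ric(\omega)$ away from its zeros. So $\log|s|^2$ is harmonic there, and
\begin{equation}\label{max}
\sup_M|s|=\sup_{\partial M}|s| .
\end{equation}

The usual Schwarz lemma requires a lower Ricci bound. In the next result, a power of $|s|$ takes its place.

\begin{proposition}\label{schwarz}
Let $w:M\to\CC^N$ be holomorphic with $|w|\le1$, and let $s$ be a holomorphic section of $K_M$. Put $u=\tr_\omega dd^c|w|^2$. For each integer $p\ge2$,
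\[
\int_M u^{p+1}|s|^{2p^2}\,dV\le C,
\]
where $C$ depends only on $n$, $p$, the area of $\partial M$, and the suprema over $\partial M$ of $|s|$, $|\nabla s|$, $|\partial w|$ and $|\nabla\partial w|$.
\end{proposition}

\begin{proof}
We compute in unitary frames, away from the zeros of $s$. Put
\[
T_{j\bar k}=\sum_aw^a_j\overline{w^a_k},\qquad v=1+u,\qquad P_{j\bar k}=\delta_{jk}-v^{-1}T_{j\bar k},\qquad G=\log|s|^2 .
\]
Since $\tr T=u$, we have $0\le P\le I$. We write $\langle\cdot,\cdot\rangle_P$ and $|\cdot|_P$ for the Hermitian form defined by $P$ on $(1,0)$-forms and for its norm. Since $w$ is holomorphic, $\sum_j\nabla_{\bar j}T_{j\bar k}=u_{\bar k}$. Thus
\begin{equation}\label{divfree}
\sum_j\nabla_{\bar j}(vP_{j\bar k})=0 .
\end{equation}

The Bochner formula gives $\Delta u=|\nabla\partial w|^2+\sum R_{k\bar j}T_{j\bar k}$, and $|\partial u|^2\le u|\nabla\partial w|^2$. The Ricci tensor $R_{k\bar j}=G_{k\bar j}$ is trace-free, so
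\[
\Delta\log v\ge v^{-1}\sum R_{k\bar j}T_{j\bar k}=-\sum G_{k\bar j}P_{j\bar k}.
\]
Let $H=\log v+pG+|w|^2$ and $W=e^{pH}$. Using $\Delta G=0$ and $\Delta|w|^2=u$, we get
\begin{equation}\label{DW}
\tfrac1p\Delta W\ge W\Big(u+p|\partial H|^2-\sum G_{k\bar j}P_{j\bar k}\Big).
\end{equation}
Let $\xi_j=W\sum_kP_{j\bar k}G_k$. By \eqref{divfree},
\begin{equation}\label{divxi}
\sum_j\nabla_{\bar j}\xi_j=W\sum G_{k\bar j}P_{j\bar k}+W\big\langle\partial G,\partial\log(W/v)\big\rangle_P .
\end{equation}
Now $\log(W/v)=(p-1)H+pG+|w|^2$, and $|\partial|w|^2|\le\sqrt u$. Add the real part of \eqref{divxi} to \eqref{DW}. The Ricci terms cancel, and
\begin{align*}
\tfrac1p\Delta W+\operatorname{Re}\sum_j\nabla_{\bar j}\xi_j
&\ge W\Big(u+p|\partial H|^2+p|\partial G|_P^2-p|\partial G|_P|\partial H|-|\partial G|_P\sqrt u\Big)\\
&\ge W\Big(\tfrac12u+\big(p-\tfrac p4-\tfrac12\big)|\partial G|_P^2\Big)\ \ge\ \tfrac12Wu .
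\end{align*}
Both $W=v^p|s|^{2p^2}e^{p|w|^2}$ and $\xi$ are smooth across the zeros of $s$, so this inequality holds on all of $M$. Integrating it proves the proposition.
\end{proof}

\section{Compactness II. Convergence away from finitely many points}\label{convsec}

\begin{definition}
A sequence of ALE SFK surfaces has \emph{uniform ends} if there are ALE charts on a fixed region $\E=\{|x|\ge R_1\}/\Gamma$ in which $g_i-g_0$ and $J_i-J_0$ are $O(r^{-7/4})$, with constants independent of $i$.
\end{definition}

Given such a sequence, we enlarge $R_1$ so that $|x|^2$ is strictly plurisubharmonic on $\E$ for all $i$. Then no compact curve meets $\E$. After passing to a subsequence, $(g_i,J_i)$ converges on $\E$ in every $C^k_{-3/2}$ to an SFK structure $(g_\infty,J_\infty)$. We will pass to further subsequences without comment.

\subsection{Convergence of holomorphic functions}

\begin{lemma}\label{functions}
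For a sequence with uniform ends there are $w_i^a\in\A_{k_a}(X_i)$, $1\le a\le N$, which converge smoothly on compact subsets of the interior of $\E$ to functions $w^a_\infty$ with leading terms $p_a$. For any such choice, the following hold for large $i$.
\begin{enumerate}
\item The map $w_i:X_i\to Y_i\subset\CC^N$ is the Remmert reduction, and $|w_i|\to\infty$ as $|x|\to\infty$, uniformly in $i$.
\item The map $w_\infty$ identifies a neighborhood of infinity in $\E$ with a neighborhood of infinity in a normal affine deformation $Y\subset\CC^N$ of $\CC^2/\Gamma$.
\item Every polynomial vanishing on $Y$ is a limit of polynomials of bounded degree vanishing on $Y_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\A_k(\infty)$ be the space of $J_\infty$-holomorphic functions on the interior of $\E$ which are $O(r^{k+1/2})$. These functions are harmonic. By (E1), each has the form $q+O(r^{k-1/2})$ with $q$ a homogeneous polynomial of degree $k$. This $q$ is holomorphic and $\Gamma$-invariant.

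A holomorphic function $f$ which tends to zero must vanish. Otherwise $|f|$ has a positive maximum on some set $\{|x|\ge R\}$. Through each point of the strictly pseudoconvex sphere $\{|x|=R\}$ passes a holomorphic disc which otherwise lies in $\{|x|>R\}$. So the maximum is attained in the interior, which is impossible. By (F2), we conclude that $\dim\A_k(\infty)\le\dim\A_k(X_i)$.

By (E2) and the maximum principle on $X_i$, the $C^l_{k+1/2}(\E)$ norms of $f\in\A_k(X_i)$ are controlled, uniformly in $i$, by the $L^2$ norm of $f$ on a fixed annulus. So orthonormal bases of $\A_k(X_i)$ converge to independent elements of $\A_k(\infty)$. Thus the dimensions are equal, and $\A_k(X_i)$ converges to $\A_k(\infty)$. In particular, the filtered algebra $\A(\infty)=\bigcup_k\A_k(\infty)$ has associated graded algebra $\CC[z]^\Gamma$, and the $w_i^a$ exist.

The Rees algebra exhibits $Y=\operatorname{Spec}\A(\infty)$ as a deformation of $\CC^2/\Gamma$, so $Y$ is normal. The $w^a_\infty$ generate $\A(\infty)$. Their leading terms embed $(\CC^2\setminus0)/\Gamma$, which gives (2).

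By (E1), the leading terms of the $w_i^a$ converge to the $p_a$, with remainders which are uniformly $O(r^{k_a-1/2})$. For large $i$ these leading terms generate $\CC[z]^\Gamma$, and (1) follows from (F2).

Finally, give the $a$-th variable the weight $k_a$. Evaluation at $w_i$ maps the polynomials of weighted degree at most $k$ onto $\A_k(X_i)$, and likewise for $i=\infty$. These linear maps converge and have the same rank. So their kernels converge, which is (3).
\end{proof}

\subsection{Convergence of the metrics}
Assume now also that $b_2(X_i)$ is bounded. By (F2), we may assume that $X_i$ is obtained from the minimal resolution of $Y_i$ by a fixed number $b$ of blow-ups. Let $y_{i,1},\dots,y_{i,b}\in Y_i$ be the images of their centers. These points are bounded by the maximum principle, so we may assume that $y_{i,l}\to y_l$. By Lemma~\ref{functions}(3), all limit points of the $Y_i$ lie in $Y$. Put
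\[
\Sigma=\Sing Y\cup\{y_1,\dots,y_b\}.
\]

\begin{proposition}\label{interior}
The metric $g_\infty$ extends from a neighborhood of infinity to an SFK metric on $Y\setminus\Sigma$, and conclusions \textup{(1)} and \textup{(2)} of Theorem~\ref{compactness} hold.
\end{proposition}

\begin{proof}
\emph{Step 1: charts.} Let $y\in Y$ be a smooth point. Choose polynomials $Q_1,\dots,Q_{N-2}$ which vanish on $Y$ and have independent differentials at $y$. After reordering the coordinates,
\[
\det\big(\partial Q_j/\partial w^a\big)_{a\ge3}(y)\ne0 .
\]
Choose $Q_{j,i}\to Q_j$ vanishing on $Y_i$. Near $y$, the common zero set of the $Q_{j,i}$ is a graph over a fixed ball in the $(w^1,w^2)$-plane, and these graphs converge smoothly to $Y$.

Since $Y_i$ has pure dimension two, near $y$ it is either this whole graph or empty. Along a subsequence, the set of $y$ for which the first case holds is open and closed in the connected set $Y\setminus\Sing Y$. It contains the end, so the first case always holds. If $y\notin\Sigma$, then $w_i$ is an isomorphism over a fixed neighborhood of $y$. Thus $(w_i^1,w_i^2)$ is a holomorphic chart from an open set $B_i\subset X_i$ onto a fixed ball.

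\emph{Step 2: anticanonical sections.} Fix $y\notin\Sigma$. The polynomial bivector field
\[
\tau_i=(dQ_{1,i}\wedge\dots\wedge dQ_{N-2,i})\,\lrcorner\,(\partial_1\wedge\dots\wedge\partial_N)
\]
is tangent to the smooth part of $Y_i$, so it defines a section of $-K$ there.

We claim that it extends holomorphically to the minimal resolution of $Y_i$. Write its divisor there as $Z+\sum c_jE_j$, where the $E_j$ are the exceptional curves and $Z\ge0$ contains none of them. Then
\[
\Big(\sum c_jE_j\Big)\cdot E_l=-K\cdot E_l-Z\cdot E_l\le0\quad\text{for all }l.
\]
The intersection matrix is negative definite, so all $c_j\ge0$. This proves the claim.

A section of $-K$ lifts to the blow-up of any point at which it vanishes. Choose affine functions $\ell_{i,l}\to\ell_l$ on $\CC^N$ with $\ell_{i,l}(y_{i,l})=0$ and $\ell_l(y)\ne0$. Then $t_i=\ell_{i,1}\cdots\ell_{i,b}\,\tau_i$ is a holomorphic section of $-K_{X_i}$. Its pairing with $s_i=dw_i^1\wedge dw_i^2$ is $h_i(w_i)$, where the polynomials $h_i$ converge to
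\[
h_y=\pm\,\ell_1\cdots\ell_b\det\big(\partial Q_j/\partial w^a\big)_{a\ge3},\qquad h_y(y)\ne0 .
\]

\emph{Step 3: estimates.} Let $M_i=X_i\setminus\{|x|>R_2\}$. By Lemma~\ref{functions}, we can fix $R_2$ so large that $w_\infty$ is an embedding near $\{|x|=R_2\}$, and that $M_i$ contains $B_i$ and the preimage of a fixed neighborhood of $\Sigma$. Near $\partial M_i$ the metrics, the maps $w_i$ and the sections $s_i,t_i$ all converge smoothly. By the maximum principle and \eqref{max},
\begin{equation}\label{st}
|w_i|\le C,\qquad |dw_i^a\wedge dw_i^{a'}|\le C,\qquad |t_i|\le C\qquad\text{on }M_i .
\end{equation}
Consequently
\begin{equation}\label{slow}
|s_i|=|h_i(w_i)|/|t_i|\ge C^{-1}|h_i(w_i)|\qquad\text{on }M_i.
\end{equation}
After shrinking the ball, $C^{-1}\le|s_i|\le C$ on $B_i$. This says that $\omega_i^2$ is uniformly comparable to $\omega_0^2$ in the chart.

Apply Proposition~\ref{schwarz} to $s_i$ and a fixed multiple of $w_i$. It bounds $\tr_{\omega_i}\omega_0$ in $L^p(B_i)$ for every $p$. In dimension two,
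\[
\tr_{\omega_0}\omega_i=(\omega_i^2/\omega_0^2)\tr_{\omega_i}\omega_0,
\]
so this trace is bounded in $L^p$ as well. By (C1), the metrics are uniformly positive and bounded with all derivatives on a smaller ball. A diagonal argument gives the limit $g_\infty$ on $Y\setminus\Sigma$.

\emph{Step 4: conclusion.} On a large compact part of $Y\setminus U$, define $\psi_i$ by projecting to the nearest point of $Y_i$ and applying $w_i^{-1}$. Near infinity, define $\psi_i$ by the charts on $\E$. On a fixed annulus where both are defined, the two maps differ by diffeomorphisms which converge smoothly to the identity. So we can join them with a cutoff. Together with Step 1 this gives (1).

For (2), the second bound in \eqref{st} gives $\omega_E^2\le C\omega_\infty^2$ near $\Sigma$. Inequality \eqref{slow} gives $|h_y|^2\omega_\infty^2\le C_y\,\omega_E^2$ there. The polynomials $h_y$ have no common zero on $Y\setminus\Sigma$, so the same is true of finitely many of them. Now apply the Nullstellensatz.
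\end{proof}

\subsection{Completion of proof of Theorem \ref{compactness}}
It remains to choose the scale. Call $R>0$ \emph{admissible} for $g$ if there is an ALE chart on $\{|x|\ge R\}/\Gamma$ in which
\[
\sum_{k\le3}|x|^k|\partial^k(g-g_0)|\le10^{-2}\,(R/|x|)^{3/2}.
\]
Large $R$ are admissible by (F1). Let $\sigma(g)$ be the infimum of the admissible $R$.

If $g$ is not flat, then $\sigma(g)>0$. Indeed, suppose that $R_j\to0$ are admissible. Since $g$ has bounded geometry, the spheres $\{|x|=R_j\}$ lie in geodesic balls whose radii tend to zero. The complement of such a ball is connected and unbounded, so it lies in the chart. There $|Rm|\le CR_j^{3/2}|x|^{-7/2}$, and hence $Rm=0$.

Rescale the given metrics so that $\sigma(g_i)=1$.

\begin{lemma}
The rescaled sequence has uniform ends.
\end{lemma}

\begin{proof}
All bounds below are uniform in $i$. The radius $2$ is admissible. An SFK surface satisfies the elliptic system \cite{TV1}
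\[
\Delta Ric=Rm*Ric,\qquad\Delta Rm=\nabla^2Ric*g+Rm*Rm .
\]
So $|\nabla^kRm|\le C_kr^{-7/2-k}$ for $r\ge4$.

The coordinate functions have Laplacian of size $r^{-5/2}$. Solving an exterior Dirichlet problem with weight $-1/2$ gives equivariant harmonic coordinates on a fixed exterior region \cite{Ba}. In these coordinates $g_i-g_0=O(r^{-3/2})$, with all derivatives.

Then $\Delta_0Ric=O(r^{-7})$, so $Ric=O(r^{-15/4})$ by (E1). The formula for the Ricci tensor in harmonic coordinates gives $\Delta_0(g_i-g_0)=O(r^{-15/4})$. So $g_i-g_0=O(r^{-7/4})$, again by (E1). The same rate for $J_i-J_0$ follows from $\nabla J_i=0$.
\end{proof}

Proposition~\ref{interior} now gives (1) and (2). Suppose that the limit is the flat cone, with $\Sigma$ contained in a vertex. By (1), for large $i$ the restriction of $\psi_i$ to $\{|x|\ge1/2\}/\Gamma$ shows that $1/2$ is admissible. This contradicts $\sigma(g_i)=1$.

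If the $X_i$ are minimal, then $b=0$ and $\Sigma=\Sing Y$. If $g_\infty$ were flat, its end would be holomorphically isometric to the end of the cone. Then $Y=\CC^2/\Gamma$, and $g_\infty$ would be the cone metric by analyticity. We have just excluded this. \qed

\section{Collapsing I. Very general deformations}\label{gensec}

\begin{proposition}\label{generic}
Let $(X,g,J)$ be ALE SFK. There are arbitrarily small deformations $J'$ of $J$ such that:
\begin{enumerate}
\item $(X,J')$ carries an ALE SFK metric with group $\Gamma$;
\item every irreducible compact curve in $(X,J')$ is a $(-1)$-curve;
\item if $\C(X)\le0$, then $L$ is not big on the compactification of $(X,J')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S$ be the minimal resolution of the complex space underlying $\hat X$. The reduced preimage of $D$ is a normal crossing tree of rational curves $B=B_0+\sum_{j\ge1}B_j$, where $B_0$ is the proper transform. The pull-back of $L$, which we also call $L$, is
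\[
L=-\Big(K_S+B_0+\sum_{j\ge1}b_jB_j\Big),\qquad0\le b_j<1 .
\]

\emph{Step 1: a vanishing theorem.} Let $C$ be empty or a smooth compact curve in $X$. We claim that
\begin{equation}\label{H2}
H^2\big(S,T_S(-\log(B+C))\big)=0 .
\end{equation}
The dual space consists of sections of $\Omega^1_S(\log(B+C))\otimes K_S$. Such a section lifts to a section of $\Omega^1(\log\Lambda)\otimes K(\Lambda)$ on $\mathcal U$. On $\Lambda$ this bundle is an extension of $\oo(-2)$ by $\oo(-4)$, and the conormal bundle is $\oo(-1)$. So the section vanishes to infinite order along $\Lambda$, and is zero.

\emph{Step 2: the family.} By \eqref{H2} with $C$ empty, the pair $(S,B)$ has a Kuranishi family $(S_t,B_t)$ over a ball \cite{Ka}. After shrinking the ball, its Kodaira--Spencer map is onto $H^1(S_t,T(-\log B_t))$ at every $t$.

Contracting the curves $B_j$, $j\geq1$, gives a family of orbifolds $\hat X_t$. It is locally trivial, because cyclic quotient singularities have no nontrivial equisingular deformations. The $\Gamma$-covers $\mathcal U_t$ of neighborhoods of $D$ form a family, and the representation of $\Gamma$ on $H^0(\Lambda,\oo(1))$ is constant. The construction of the chart in (F1) uses only the vanishing of cohomology groups, so it can be done smoothly in $t$. We may therefore identify all the $\hat X_t$ smoothly so that the chart $z$ is independent of $t$. Then $J_t-J=O(|t|r^{-3})$.

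By (F1) and (F3), we can write $\omega=\theta+dd^c\Phi$. Here $\theta$ is a smooth closed $(1,1)$-form on $\hat X$, and $\Phi=\frac12|z|^2+O(r^{1/2})$. Since $H^{0,2}(\hat X_t)=0$, Hodge theory extends $\theta$ to a smooth family of closed real forms $\theta_t$ of type $(1,1)$ for $J_t$. For small $t$, the forms $\theta_t+dd^c_{J_t}\Phi$ are ALE K\"ahler, and they vary continuously in $C^k_{-3/2}$. So (1) holds for all small $t$, by (F3).

\emph{Step 3: very general fibers.} The surfaces $S_t$ are rational, so each integral class determines a line bundle on every fiber. The locus where this bundle has a section is analytic. Choose $t$ outside all those loci which are proper subsets; there are countably many. We now drop $t$ from the notation.

Let $C\subset S$ be a smooth rational curve with $C^2<0$. Its class is effective on all fibers, with $h^0=1$ on nearby fibers. So $C$ extends to a family of curves. Suppose that $C\not\subset B$, that $B+C$ has normal crossings, and that \eqref{H2} holds for $C$. From the sequence
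\[
0\to T_S(-\log(B+C))\to T_S(-\log B)\to N_C\to0
\]
we see that $H^1(T_S(-\log B))\to H^1(N_C)$ is onto. This map is also zero, because $C$ persists and the Kodaira--Spencer map is onto. Hence $H^1(N_C)=0$, that is,
\begin{equation}\label{minusone}
C^2=-1 .
\end{equation}
By (F2), every irreducible compact curve in $X$ is smooth and rational, with negative square. Step 1 and \eqref{minusone} now give (2).

\emph{Step 4: bigness.} Suppose that $L^2=\C(X)\le0$ and that $L$ is big. Then $L$ is not nef, so $L\cdot C<0$ for some irreducible curve $C$. We have $C\not\subset B$, since $L\cdot B_0>0$ and $L\cdot B_j=0$ for $j\ge1$.

Let $P$ be the positive part of the Zariski decomposition of $L$. Then $P\cdot C=0$, and $C^2<0$. Also $P\cdot B_j=0$ for $j\ge1$, because the decomposition is pulled back from $\hat X$. Therefore
\[
P\cdot(K_S+B+C)=-P\cdot L=-P^2<0 .
\]
Since $P$ is nef and $S$ is rational, $h^1(\oo_{B+C})=h^0(K_S+B+C)=0$. (This is an argument from the theory of anticanonical models; compare \cite{Sa}.) It follows that $C$ is smooth and rational and that $B\cdot C\le1$. In particular, $B+C$ has normal crossings. By adjunction,
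\[
0>L\cdot C\ge-K_S\cdot C-1=C^2+1,
\]
so $C^2\le-2$.

On the other hand, $-K_S=L+B_0+\sum b_jB_j$ is big. By the Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV2}, a big line bundle has no nonzero map to $\Omega^1_S(\log(B+C))$. By Serre duality, \eqref{H2} holds for $C$. This contradicts \eqref{minusone}, and proves (3).
\end{proof}

\section{Collapsing II. The anticanonical ray}\label{raysec}

In this section $X$ is a fixed ALE K\"ahler surface all of whose irreducible compact curves are $(-1)$-curves. By (F2), $\hat X$ is the blow-up, at distinct points of a smooth affine part, of an orbifold on which $D$ is ample. So any class in $H^2(X,\RR)$ which is positive on the $(-1)$-curves is the restriction of a K\"ahler class on $\hat X$: just add a large multiple of $D$. This applies to $c_1(X)$.

Fix K\"ahler forms $\theta_0,\theta_1$ on $\hat X$ with $[\theta_1]|_X=2\pi c_1(X)$. Put
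\[
\theta_s=(1-s)\theta_0+s\theta_1\quad(0\le s\le1),\qquad\theta_s=s\theta_1\quad(s\ge1).
\]
Fix a smooth plurisubharmonic function $\varrho$ on $X$ which equals $\frac12|z|^2$ near infinity. Let $\mathcal P_s$ be the set of K\"ahler forms
\[
\omega=\theta_s+dd^c\Phi,\qquad\Phi=\varrho+\phi,\qquad\phi=O(r^{1/2}).
\]
By (F3), the forms in Theorem~\ref{ray} lie in $\mathcal P_{\lambda_i}$.

\subsection{Control of the scale}
Call $R$ \emph{good} for $\omega\in\mathcal P_s$ if $R\ge A\sqrt{1+s}$ and
\[
|\partial^k\phi|\le\epsilon R^{3/2}|z|^{1/2-k}\qquad\text{for }|z|\ge R,\ 1\le k\le5 .
\]
The constants $A$ and $\epsilon$ are fixed so that $\omega$ is then within $10^{-2}$ of $\omega_0$ on $\{|z|\ge R\}$. All large $R$ are good. Let $R(\omega)$ be the smallest good $R$. Given a good $R$, we put $\Omega_R=X\setminus\{|z|\geq 2R\}$ and normalize $\phi$ to vanish at a point of $\partial\Omega_R$.

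Suppose that $\omega_i\in\mathcal P_{s_i}$ are SFK and that $R_i$ is good for $\omega_i$. Pass to $R_i^{-2}\omega_i$, $R_i^{-2}\phi_i$ and the chart $z/R_i$. The background form is then uniformly $\omega_0+O(r^{-2})$, and Schauder estimates bound all derivatives of the potential. The SFK equation gives $\Delta_0^2\phi_i=O(r^{-4})$ for the rescaled potentials, so by (E1)
\begin{equation}\label{quarter}
\phi_i=O(r^{1/4})\quad\text{uniformly, after rescaling.}
\end{equation}
In particular the rescaled sequence has uniform ends.

Fix $w^a\in\A_{k_a}(X)$ with leading terms $p_a$. If $R_i\to\infty$, apply Proposition~\ref{interior} with $w_i^a=R_i^{-k_a}w^a$, which converge to $p_a$. Then $Y=\CC^2/\Gamma$ and $\Sigma\subset\{0\}$. Lifting to the cover, we obtain:
\begin{enumerate}
\item[$(*)$] In the charts $z/R_i$, the forms $R_i^{-2}\omega_i$ subconverge smoothly on $\CC^2\setminus0$ to an SFK form $\omega_\infty$, and $|\log(\omega_\infty^2/\omega_0^2)|\le C(1+|\log|z||)$ near $0$.
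\end{enumerate}

The non-collapsing hypothesis enters only through the next lemma.

\begin{lemma}\label{core}
Let $\omega\in\mathcal P_s$ be SFK with $\V(\omega)\ge v$, and let $R$ be good. There is a constant $C$, independent of $\omega$, $s$ and $R$, such that:
\begin{enumerate}
\item $\Vol(\Omega_R)\le CR^4$;
\item if $\Delta f\ge-1$ on $\Omega_R$, then $\sup_{\Omega_R}f\le\sup_{\partial\Omega_R}f+CR^2$;
\item $\Phi\ge-CR^2$ on $\Omega_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Stokes' theorem,
\[
\int_{\Omega_{2R}}\omega^2=\int_{\Omega_{2R}}\theta_s^2+\int_{\partial\Omega_{2R}}d^c\Phi\wedge(\omega+\theta_s)\le C(1+s)^2+CR^4\le CR^4 .
\]
Balls of radius $R$ centered in $\Omega_R$ lie in $\Omega_{2R}$ and have volume at least $vR^4$. So the connected set $\Omega_R$ has diameter at most $CR$, and Lemma~\ref{torsion} gives (2). Finally $\Delta\Phi=2-\tr_\omega\theta_s\le2$, so (2) applies to $-\Phi/2$.
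\end{proof}

\begin{proposition}\label{scale}
If $\omega\in\mathcal P_s$ is SFK and $\V(\omega)\ge v$, then $R(\omega)\le C\sqrt{1+s}$, with $C$ independent of $\omega$ and $s$.
\end{proposition}

\begin{proof}
Suppose that $R_i=R(\omega_i)$ satisfies $R_i^2/(1+s_i)\to\infty$. Rescale as in $(*)$. The rescaled forms $\theta_{s_i}$ tend to zero. The rescaled potentials $\Phi_i$ are bounded below by Lemma~\ref{core}, and their complex Hessians converge. By the Harnack inequality and Schauder estimates, they subconverge smoothly on $\CC^2\setminus0$ to a function
\[
u=\tfrac12|z|^2+\phi_\infty,\qquad\phi_\infty=O(r^{1/4}),\qquad dd^cu=\omega_\infty .
\]
This $u$ is bounded below near $0$. So it extends to a locally bounded plurisubharmonic function on $\CC^2$.

The function $F=\log(\omega_\infty^2/\omega_0^2)$ is $\omega_\infty$-harmonic, and it is $O(r^{-7/4})$ at infinity. We claim that $F=0$. Let $\ell=\log|z|^2$, and let $\bar u(t)$ be the mean of $u$ over the sphere $\{\ell=t\}$. Then
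\[
\int_{\{\ell=t\}}d^c\ell\wedge dd^cu=\int_{\{\ell=t\}}d^cu\wedge dd^c\ell=4\pi^2\bar u'(t).
\]
Since $u$ is bounded near $0$, integration in $t$ gives
\begin{equation}\label{finite}
\int_{\{\ell<0\}}|\nabla\ell|^2\,\omega_\infty^2<\infty .
\end{equation}
Let $\chi_j$ be a cutoff which depends linearly on $\ell$ on $\{-2j\le\ell\le-j\}$, rising from $0$ to $1$ there, and which decreases to $0$ on $\{j\le|z|\le2j\}$. By $(*)$, $|F|\le Cj$ on the first region. Since $F$ is harmonic,
\[
\int\chi_j^2|\nabla F|^2\omega_\infty^2\le4\int F^2|\nabla\chi_j|^2\omega_\infty^2\le C\int_{\{\ell\le-j\}}|\nabla\ell|^2\omega_\infty^2+Cj^{-3/2}.
\]
The right side tends to zero by \eqref{finite}. So $F$ is constant, and hence zero.

The Monge--Amp\`ere measure of a locally bounded plurisubharmonic function does not charge points \cite{BT}. Thus $(dd^cu)^2=\omega_0^2$ on all of $\CC^2$. At infinity this gives $\Delta_0\phi_\infty=O(r^{-7/2})$, so $\phi_\infty$ tends to a constant by (E1). The comparison principle \cite{BT} on large balls shows that $\phi_\infty$ is constant.

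By \eqref{quarter}, $R_i/2$ is then good for large $i$. This contradicts the definition of $R_i$.
\end{proof}

\subsection{Bounded classes}

\begin{proposition}\label{closed}
Let $\omega_i\in\mathcal P_{s_i}$ be SFK, with $s_i\to s<\infty$ and $\V(\omega_i)\ge v$. Then $\mathcal P_s$ contains an SFK metric.
\end{proposition}

For minimal $X$ this is a case of the main theorem of \cite{HV2}. We also need the non-minimal case.

\begin{proof}
By Proposition~\ref{scale}, a fixed $R$ is good for all $i$. Apply Proposition~\ref{interior} with $w_i=w$. It shows that the $\omega_i$ subconverge smoothly away from the $(-1)$-curves. By Lemma~\ref{core}(3) and the Harnack inequality, so do the $\Phi_i$.

Let $E$ be a $(-1)$-curve. Identify a neighborhood of $E$ with the part $\{|\zeta|<3\}$ of the blow-up $\mathbb F_1$ of $\PP^2$ at the origin. Fix a K\"ahler form $\beta$ on $\mathbb F_1$ with $\int_E\beta=1$. The areas $a_i=\int_E\omega_i$ have a positive limit. On this neighborhood,
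\[
\omega_i/a_i=\beta+dd^c\varphi_i ,
\]
where the $\varphi_i$ subconverge smoothly away from $E$.

Let $\chi$ be a cutoff equal to $1$ for $|\zeta|\le1$ and to $0$ for $|\zeta|\ge2$. Let $\gamma\ge0$ be a closed $(1,1)$-form on $\mathbb F_1$ which vanishes near $E$ and is positive on $\{1\le|\zeta|\le2\}$. For a large fixed $A'$, the forms
\[
\tilde\omega_i=\beta+dd^c(\chi\varphi_i)+A'\gamma
\]
are K\"ahler and lie in a fixed class. They equal $\omega_i/a_i$ near $E$, and they subconverge smoothly to a K\"ahler form away from $E$. So their scalar curvatures are bounded.

The sections $\zeta_j\,\partial_{\zeta_1}\wedge\partial_{\zeta_2}$, $j=1,2$, generate $-K$ along $E$. By \eqref{max}, their $\omega_i$-norms are bounded near $E$. Hence $\tilde\omega_i^2\le C\beta^2$, and the entropies are bounded. By (C2) and (C1), the $\omega_i$ subconverge smoothly across $E$. By \eqref{quarter}, the limit lies in $\mathcal P_s$.
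\end{proof}

\subsection{Proof of Theorem \ref{ray}}
Suppose that $\V(\omega_i)\ge v>0$ along a subsequence. We will show that $L$ is big. By Proposition~\ref{scale}, the radii $R_i=C\sqrt{\lambda_i}$ are good, so $(*)$ applies.

The orbifold line bundle $K_{\hat X}+3D$ has class $K_c$, and it is flat along $D$. Choose a smooth Hermitian metric on it which is flat along $D$. This metric defines a volume form $\mu$ on $X$, and we can normalize it so that $\mu/\omega_0^2\to1$ at infinity. The form $\theta=-dd^c\log\mu$ extends smoothly to $\hat X$, represents $-2\pi K_c$, and restricts to zero on $D$.

Under the dilations by $R_i$, a smooth form $\eta$ on $\hat X$ converges on $\CC^2\setminus0$ to the pull-back $\eta_D$ of $\eta|_\Lambda$ by the projection $\CC^2\setminus0\to\PP^1$. In particular, $\theta$ converges to zero.

\emph{Step 1: an integrability estimate.} The classes $[\theta_1]$ and $[\theta]$ differ by a multiple of $D$. So $\theta_1=\theta+dd^c\psi$ on $X$, where $\psi$ is a multiple of $\log|z|^2$ plus a function smooth on $\hat X$, near $D$. Put
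\[
u_i=\psi+\Phi_i/\lambda_i-c_i,\qquad F_i=\log(\omega_i^2/\mu),\qquad f_i=u_i+F_i .
\]
Here the constants $c_i$ are chosen so that $u_i$, and hence $f_i$, is uniformly bounded on $\partial\Omega_{R_i}$. We have
\[
\omega_i=\lambda_i(\theta+dd^cu_i),\qquad dd^cf_i=\omega_i/\lambda_i-Ric(\omega_i).
\]
As $\omega_i$ is scalar-flat, $\Delta f_i=2/\lambda_i$. The maximum principle and Lemma~\ref{core}(2) give $|f_i|\le C$ on $\Omega_{R_i}$. By Lemma~\ref{core}(1),
\begin{equation}\label{skoda}
\int_{\Omega_{R_i}}e^{-u_i}\mu=\int_{\Omega_{R_i}}e^{-f_i}\omega_i^2\le CR_i^4 .
\end{equation}

By $(*)$, the functions $F_i$ converge in the rescaled charts. So the $u_i$ are locally bounded there, and they subconverge smoothly on $\{0<|z|<2\}$ to a plurisubharmonic function $u$. Extend $u$ across the origin, and let $\nu$ be its Lelong number there, normalized so that $\log|z|^2$ has Lelong number $1$.

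By \eqref{skoda} and Fatou's lemma, $e^{-u}$ is integrable near $0$. Since $u\le\nu\log|z|^2+C$, the function $|z|^{-2\nu}$ is integrable near $0$ in $\CC^2$. Hence
\begin{equation}\label{nu}
\nu<2 .
\end{equation}

\emph{Step 2: the Lelong number is bounded below by positivity.} Let $\eta$ be any K\"ahler form on $\hat X$, and let $0<\rho<1$. Integrate the positive form $(\theta+dd^cu_i)\wedge\eta$ over $X\setminus\{|z|>\rho R_i\}$. Apply Stokes' theorem and let $i\to\infty$. This gives
\[
0\le-2\pi K_c\cdot[\eta]+\frac1{|\Gamma|}\int_{\{|z|=\rho\}}d^cu\wedge\eta_D .
\]
Compute the last integral by first integrating over the Hopf circles. For a complex line $l$ through $0$, the integral of $d^cu$ over $l\cap\{|z|=\rho\}$ decreases, as $\rho\to0$, to $2\pi$ times the Lelong number of $u|_l$. For almost every $l$ that Lelong number is $\nu$. By monotone convergence,
\[
(\nu D-K_c)\cdot[\eta]\ge0 .
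\]
This holds for every K\"ahler class, so $\nu D-K_c$ is pseudo-effective. The divisor $D$ is big. By \eqref{L} and \eqref{nu},
\[
L=(\nu D-K_c)+(2-\nu)D
\]
is big, contrary to hypothesis. \qed

\subsection{Completion of proof of Theorem \ref{dichotomy}}
Part (a) is proved in \cite[\S2.4]{HV2}. The Sobolev inequality obtained there is scale-invariant, so it bounds $\V$ from below at all scales.

For (b), take $J'$ as in Proposition~\ref{generic}. Choose $\theta_0$ so that $\mathcal P_0$ contains the SFK metric on $(X,J')$ given by that proposition. Suppose that $\V\ge v>0$ for all SFK metrics in $\bigcup_s\mathcal P_s$.

The set of $s\in[0,\infty)$ for which $\mathcal P_s$ contains an SFK metric is nonempty. It is open by (F3), and closed by Proposition~\ref{closed}. So it is all of $[0,\infty)$. Letting $s\to\infty$ contradicts Theorem~\ref{ray}. \qed

\section{Examples}

\subsection{Proof of Corollary \ref{minres}}
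The minimal resolution $X$ carries ALE SFK metrics \cite{Kr,CS,LV}. By Theorem~\ref{dichotomy}, we only need to decide when $|\Gamma|\,|c_1^2|<4$. If $\Gamma\subset\mathrm{SU}(2)$, then $c_1=0$. So assume that $\Gamma\not\subset\mathrm{SU}(2)$ and that $|\Gamma|\,|c_1^2|<4$.

Let $-e_j$ be the self-intersection numbers of the exceptional curves, and let $-M$ be their intersection matrix. The entries of $M^{-1}$ are nonnegative, and $(M^{-1})_{jj}\ge1/e_j$. Therefore
\[
|c_1^2|=\sum_{j,l}(M^{-1})_{jl}(e_j-2)(e_l-2)\ge\sum_j\frac{(e_j-2)^2}{e_j}\ge\frac13 .
\]
So $|\Gamma|<12$. The only non-cyclic group of such order acting freely is the quaternion group, which lies in $\mathrm{SU}(2)$. Hence $\Gamma$ is cyclic, and $|\Gamma|=\det M$.

If some $e_j\ge4$, then $|c_1^2|\ge1$ and $|\Gamma|\ge4$. If two of the $e_j$ equal $3$, then $|c_1^2|\ge2/3$ and $|\Gamma|\ge8$. Both cases are excluded. So the string has a single entry $3$, with $a$ entries $2$ on one side and $b$ on the other.

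For such a string, Cramer's rule gives $|\Gamma|\,|c_1^2|=(a+1)(b+1)$. This is less than $4$ exactly for the strings $(3)$, $(3,2)$ and $(3,2,2)$. These correspond to the three groups listed. \qed

\begin{remark}
The simplest minimal example is the complement of a smooth curve of bidegree $(1,2)$ in $\PP^1\times\PP^1$, which is a deformation of $\oo(-4)$. Here $L$ has bidegree $(1,0)$, so it is not big.
\end{remark}

\subsection{Proof of Corollary \ref{yamabe}}
For $k\le3$, the Gauss--Bonnet and signature formulas bound a positive Yamabe constant below by $4\sqrt6\,\pi\sqrt{4-k}$, as in \cite[\S2.4]{HV2}.

For $k\ge4$, let $X$ be the blow-up of $\CC^2$ at $k$ collinear points. It carries ALE SFK metrics \cite{Le}, and $\C(X)=4-k\le0$. Theorem~\ref{dichotomy} gives ALE SFK metrics $g_i$ on the underlying manifold with $\V(g_i)\to0$. Their conformal compactifications are smooth self-dual conformal classes of positive type on $\#_k\CC\PP^2$ \cite{CLW}.

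The Yamabe constant of the $i$-th class is $6\inf\|\nabla f\|_{L^2}^2/\|f\|_{L^4}^2$, where the infimum is over $f\in C_c^\infty(X)$ and the norms are those of $g_i$. A positive lower bound for these constants would give a lower bound for $\V(g_i)$. So a subsequence of them tends to zero. \qed

\section{Conclusion}
Theorem~\ref{compactness} locates all degeneration at finitely many points, and Theorem~\ref{dichotomy} says when bubbling alone fails to account for it. Two questions remain open here.

First, we do not describe the limit near $\Sigma$ beyond the bounds on its volume form. It is natural to ask whether cusps form there when $\C(X)\le0$.

Second, the proof of Theorem~\ref{dichotomy}(b) is by contradiction. It shows that the metrics in $\bigcup_s\mathcal P_s$ are not uniformly non-collapsed, but not that they exist for every $s$. If they do, Theorem~\ref{ray} shows that they collapse as $s\to\infty$, and one would like to identify their limit.

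\end{document}
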